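# Noncommutative zastava spaces and the categorification of Verma modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every KLR algebra we attach an algebra $A$, finite over its centre, together with central potentials $W_\Lambda$. For a quiver, the centre is the coordinate ring of the zastava space. In type ADE, $A$ is a noncommutative crepant resolution of that space. In every symmetrizable type and over every field, the Naisse–Vaz algebra is the Koszul dual of $A$, and matrix factorizations of $W_\Lambda$ form the derived category of the cyclotomic KLR algebra. This extends Rouquier's zastava construction beyond $\mathfrak{sl}_2$ and proves the duality expected by Maksimau and Stroppel. As an application, all cyclotomic KLR algebras of finite type have finitely generated cohomology.

## 1. Introduction

### What was known

Naisse and Vaz [NV] categorified Verma modules using an extension $B$ of the KLR algebra $R$. They also defined differentials on $B$ whose cohomologies are the cyclotomic quotients $R^\Lambda$. There are two geometric approaches to their construction.

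- Rouquier [R2] categorified the Verma module of $\mathfrak{sl}_2$ by coherent sheaves on zastava spaces, and the simple modules by matrix factorizations. For $\mathfrak{sl}_2$ the zastavas are affine spaces. In higher rank they are singular.
- Maksimau and Stroppel [MS] realized $B$, for every loop-free quiver, as a convolution algebra called the Grassmannian quiver Hecke algebra. They realized the differential and the cyclotomic quotient geometrically only for $\mathfrak{sl}_2$.

The authors of [MS] expect the two approaches to be dual. They ask for a common framework and anticipate an extension of Rouquier's construction beyond $\mathfrak{sl}_2$. We provide both.

### The algebras

Fix a field $k$, a symmetrizable Cartan datum with index set $I$, and an element $\beta$ of the positive root lattice of height $n\geq1$. Let $R=R(\beta)$ be the KLR algebra [KL, R1]. It is generated by crossings $\tau_1,\dots,\tau_{n-1}$ and by
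$$\mathsf{Pol}=\bigoplus_{\nu\in I^\beta}k[x_1,\dots,x_n]e(\nu).$$
Put $S=\mathsf{Pol}^{\mathfrak S_n}$ and $c=s_{n-1}\cdots s_1\in\mathfrak S_n$.

The **Naisse–Vaz algebra** $B=B(\beta)$ is generated by $R$ and $\Omega$ subject to
$$\Omega\phi=\phi\Omega,\qquad \Omega\tau_r=\tau_r\Omega,\qquad \Omega^2=0,\qquad \Omega\tau_1\Omega\tau_1+\tau_1\Omega\tau_1\Omega=0,$$
for $\phi\in\mathsf{Pol}$ and $r\geq2$ (see [NV, §3] and [MS, §1.2]).

The **noncommutative zastava algebra** $A=A(\beta)$ is generated by $R$ and $\pi$ subject to
$$\pi\phi=c(\phi)\pi,\qquad \pi\tau_r=\tau_{r-1}\pi\quad(r\geq 2),\qquad \pi^2\tau_1=\tau_{n-1}\pi^2 .$$
For $n=1$, omit all relations involving $\tau$. The algebra $A$ consists of KLR diagrams on a cylinder in which strands cross the seam in one direction only.

Write $A_m$ for the part of degree $m$ in $\pi$, and $B_m$ for the part of degree $m$ in $\Omega$. The *cohomological* degrees of $R$, $\Omega$ and $\pi$ are $0$, $-1$ and $2$.

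For $f=(f_i)\in k[u]^I$, put $\hat f=\sum_\nu f_{\nu_1}(x_1)e(\nu)$. There is a differential $d_f$ on $B$ with $d_f(R)=0$ and $d_f(\Omega)=\hat f$; it is a linear combination of those in [NV, §4]. Define
$$W_f=\sum_{r=1}^n\tau_r\cdots\tau_{n-1}\,\pi\,\hat f\,\tau_1\cdots\tau_{r-1}\in A_1 .$$
For a dominant weight $\Lambda$, take $f_i=u^{\langle\Lambda,\alpha_i^\vee\rangle}$ and write $d_\Lambda$, $W_\Lambda$. By [NV, §4], the quotient map $(B,d_\Lambda)\to R^\Lambda=R^\Lambda(\beta)$ is a quasi-isomorphism.

### Results

Say that $\beta$ has *finite type* if its support is a Dynkin diagram of finite type.

**Theorem A.** *Let $Z$ be the centre of $A$.*

1. *$A$ is free of finite rank over a central polynomial subring $C=S[z_1,\dots,z_n]$, where $z_p\in A_p$. The ring $Z$ is a Cohen–Macaulay domain of dimension $2n$ containing every $W_f$. There is an idempotent $e$ with $A\cong\operatorname{End}_Z(Ae)$.*
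2. *If $R$ is the KLR algebra of a loop-free quiver and $k=\mathbb C$, then $\operatorname{Spec}Z$ is the zastava space of [BFN]. In type ADE this is the space of based quasi-maps $\mathbb P^1\to G/B$ of degree $\beta$.*
3. *If $\beta$ has finite type, then $A$ has finite global dimension and $Z$ is normal. In type ADE over $\mathbb C$, the algebra $A$ is a noncommutative crepant resolution of the zastava space.*

A *factorization* of $W_f$ is a graded left $A$-module $P$ with an $A$-linear map $D$ of degree $1$ such that $D^2=W_f$. Let $\mathrm{MF}(A,W_f)$ be the homotopy category of finitely generated factorizations, modulo the thick subcategory generated by totalizations of short exact sequences [EP]. Let $D^{\rm fg}(B,d_f)$ be the derived category of dg modules whose total cohomology is finitely generated over $R$.

**Theorem B.** *In every symmetrizable type and over every field:*

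1. *$B\cong\operatorname{Ext}_A^*(R,R)$ as algebras, where $R=A/A_{\geq1}$ is viewed as a right $A$-module.*
2. *For every $f$ there is an equivalence $D^{\rm fg}(B,d_f)\simeq\mathrm{MF}(A,W_f)$. In particular,*
$$D^b(R^\Lambda\text{-mod})\simeq\mathrm{MF}(A,W_\Lambda).$$
3. *The functor inducing this equivalence intertwines the restriction functor $\mathsf E_i$ of [NV] with the boundary restriction $P\mapsto e(*,i)(P/\pi P)$, defined in §6.*

By part 1 and [MS], the Grassmannian quiver Hecke algebra is the Ext algebra of the zero section of the noncommutative zastava. Part 2 covers the universal Verma module ($f=0$), the parabolic Verma modules and the simple integrable modules.

**Theorem C.** *Suppose $\beta$ has finite type, with $k$ and $\Lambda$ arbitrary. There is a graded algebra map $Z\to HH^*(R^\Lambda)$. Through this map, $HH^*(R^\Lambda)$ and all $\operatorname{Ext}^*_{R^\Lambda}(M,M')$, for finite-dimensional $M,M'$, are finitely generated over $k[z_1,\dots,z_n]$, where $\deg z_p=2p$.*

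Thus $R^\Lambda$ satisfies the condition (Fg) of [EHSST], which underlies the theory of support varieties. Every module has complexity at most $n$. All Ext Poincaré series are rational, with denominator $\prod_{p=1}^n(1-t^{2p})$.

By [BK], this applies to cyclotomic Hecke algebras of any level whose quantum characteristic is infinite or exceeds $n$. It also applies to every block that omits a residue. Condition (Fg) was known for group algebras (Evens, Venkov) and for Iwahori–Hecke algebras of type A, and many of types B and D, in characteristic zero [Li]. I know of no earlier result covering all highest weights in higher rank.

**Examples.** For $\mathfrak{sl}_2$, the algebra $A$ is a matrix algebra over the ring of functions on $\mathbb A^{2n}$, which is the setting of [R2]. For $\beta=\alpha_1+\alpha_2$ in type $A_2$, it is the usual noncommutative resolution of the conifold $u_1u_2=(x_1-x_2)z_2$, and $W_f=f_1(x_1)u_1+f_2(x_2)u_2$.

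### Credit and scope

The localization $A[\pi^{-1}]$ is the cylindrical KLR algebra from the theory of Coulomb branches [Web, Wee]. Webster showed that its framed versions give noncommutative resolutions of Coulomb branches admitting a BFN resolution. That result does not cover zastavas: in type ADE, inverting $\pi$ removes the boundary, which contains all the singularities.

Theorem B(2) is a noncommutative analogue of the theorem of Isik and Shipman [Is, Sh], in the spirit of Positselski's curved Koszul duality. Section 3 adapts Priddy's PBW argument [Pr]. The use of monopole operators and codimension-one arguments in §4 follows [BFN, Wee].

We do not identify $\operatorname{Spec}Z$ with a quasi-map space in non-symmetric types, and we do not prove Theorem C in affine type.

## 2. Conventions

The algebra $R$ is defined using the usual homogeneous polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$. For $i\ne j$, the leading coefficient of $Q_{ij}$ in each variable is a nonzero constant. Put $\epsilon_r=\sum_{\nu_r=\nu_{r+1}}e(\nu)$, and normalize the crossings by $\tau_rx_{r+1}-x_r\tau_r=\epsilon_r$. Other conventions differ by a rescaling that preserves the relations of $B$.

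Let $R^{(p)}$ be the subalgebra generated by $\mathsf{Pol}$ and the $\tau_r$ with $r\neq p$. Put $\mathfrak S^{(p)}=\mathfrak S_p\times\mathfrak S_{n-p}$. We use the following standard facts [KL, R1].

**(K1)** Distant crossings commute. The elements $\tau_r^2$, $\ \tau_r\phi-s_r(\phi)\tau_r$ and $\tau_r\tau_{r+1}\tau_r-\tau_{r+1}\tau_r\tau_{r+1}$ lie in $\mathsf{Pol}$. If $\nu_r\ne\nu_{r+1}$, then $\tau_r^2e(\nu)=Q_{\nu_r\nu_{r+1}}(x_r,x_{r+1})e(\nu)$.

**(K2)** The elements $\tau_w$, one for each $w\in\mathfrak S_n$, form a $\mathsf{Pol}$-basis of $R$. Hence a parabolic subalgebra is free over a smaller one, on either side, with a basis indexed by minimal coset representatives.

**(K3)** $S$ is a central polynomial ring in $n$ variables, and $\mathsf{Pol}$ is free of finite rank over it. Put $F=\operatorname{Frac}S$, let a subscript $F$ denote localization, and put $\mathbb L=\mathsf{Pol}_F$. Choose factorizations $Q_{ij}(u,v)=P_{ij}(u,v)P_{ji}(v,u)$. For $a\ne b$, define $\zeta_{ab}\in\mathbb L^\times$ by
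$$\zeta_{ab}\,e(\nu)=\begin{cases}P_{\nu_a\nu_b}(x_a,x_b)\,e(\nu)&\nu_a\neq\nu_b,\\ (x_a-x_b)^{-1}e(\nu)&\nu_a=\nu_b.\end{cases}$$
Then $R\subset R_F=\mathbb L\rtimes\mathfrak S_n\cong\operatorname{End}_F(\mathbb L)$, with $\tau_r=\zeta_{r,r+1}(s_r-\epsilon_r)$.

Let $\widetilde{\mathfrak S}_n$ be the group of bijections of $\mathbb Z$ commuting with $a\mapsto a+n$. Let $y_a$ subtract $n$ from the integers congruent to $a$ and fix the others. Then
$$\mathbb L[y_1^{\pm1},\dots,y_n^{\pm1}]\rtimes\mathfrak S_n=\mathbb L\rtimes\widetilde{\mathfrak S}_n.$$
The element $y_nc=cy_1$ is the shift $a\mapsto a-1$, so conjugation by it lowers all indices by one modulo $n$. We therefore obtain a homomorphism
$$A\longrightarrow\mathbb L[y_1,\dots,y_n]\rtimes\mathfrak S_n,\qquad \pi\mapsto y_nc. \tag{2.1}$$

## 3. Quadratic duality

Unadorned tensor products are over $R$. Let $V$ be the $R$-bimodule generated by $\pi$ subject to the first two relations of $A$. Define $U$ in the same way from $\Omega$ and the first two relations of $B$. Then
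$$A=T_R(V)/(N),\qquad B=T_R(U)/(N'),$$
where $N\subset V\otimes V$ and $N'\subset U\otimes U$ are the sub-bimodules generated by the remaining relations. By (K2), the elements
$$g_r=\tau_r\cdots\tau_{n-1}\pi,\qquad h_r=\Omega\tau_1\cdots\tau_{r-1}\qquad(1\le r\le n)$$
form a right $R$-basis of $V$ and a left $R$-basis of $U$, respectively. In particular $g_n=\pi$ and $h_1=\Omega$. Put $V_{>a}=\bigoplus_{r>a}g_rR$.

**Lemma 3.1.** *$V_{>a}$ is stable under left multiplication by $R^{(a)}$. Moreover,*
$$\tau_rg_a-g_a\tau_r\in V_{>r}\quad(r>a),\qquad \phi g_1-g_1\phi\in V_{>1}\quad(\phi\in\mathsf{Pol}).$$

*Proof.* For $a<n$, (K2) gives $V_{>a}=R^{(a)}\pi R$. By (K1),
$$\tau_r(\tau_a\cdots\tau_{n-1})-(\tau_a\cdots\tau_{n-1})\tau_{r-1}\in\tau_a\cdots\tau_{r-2}\,\mathsf{Pol}\,\tau_{r+1}\cdots\tau_{n-1}\subset R^{(r)}.$$
Multiplying on the right by $\pi$ gives the first congruence. When $\phi$ is moved through $\tau_1\cdots\tau_{n-1}$, each error term omits some $\tau_j$. It therefore contributes an element of $V_{>j}\subset V_{>1}$. ∎

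For a word $\mathbf r=r_1\cdots r_m$ in the letters $1,\dots,n$, put $g_{\mathbf r}=g_{r_1}\cdots g_{r_m}$ and $h_{\mathbf r}=h_{r_m}\cdots h_{r_1}$. These form a right basis of $V^{\otimes m}$ and a left basis of $U^{\otimes m}$.

Order words of equal length lexicographically. An element *has leading word* $\mathbf r$ if it lies in $g_{\mathbf r}+\sum_{\mathbf s>\mathbf r}g_{\mathbf s}R$. Leading words concatenate under tensor products, since moving a coefficient to the right changes only later letters. Call a word *normal* if it is weakly decreasing.

**Proposition 3.2.** *The $g_{\mathbf r}$ with $\mathbf r$ normal form a right $R$-basis of $A$. For any other word $\mathbf r$, the element $g_{\mathbf r}$ is a combination of normal $g_{\mathbf s}$ with $\mathbf s>\mathbf r$. The map (2.1) is injective and becomes an isomorphism over $F$.*

*Proof.* Let $a<b$, and put $J=N+V_{>a}\otimes V$. This is stable under left multiplication by $\tau_r$ for $r\neq a$. Lemma 3.1 gives
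$$g_ag_b\equiv\tau_b\cdots\tau_{n-1}\,g_a\pi\pmod J.$$
Modulo $N$ we have
$$g_a\pi=\tau_a\cdots\tau_{n-1}\pi^2\equiv\tau_a\cdots\tau_{n-2}\pi^2\tau_1\in\pi\otimes V\subset J.$$
So $g_ag_b\in J$. Hence $N$ contains an element $\rho_{ab}$ with leading word $ab$. This proves the rewriting statement and shows that normal monomials span $A$.

There are $\binom{n+m-1}{m}$ normal words of length $m$. Over $F$ the map (2.1) is surjective, and the degree $m$ part of its target is a free $R_F$-module of that same rank. Counting $F$-dimensions shows that the images of the normal monomials are independent. ∎

**Lemma 3.3.** *There is a bimodule map $\langle\,,\rangle:U\otimes V\to R$ with $\langle h_r,g_s\rangle=\delta_{rs}$.*

*Proof.* Let $\lambda:V\to R$ take the coefficient of $g_1$. By Lemma 3.1 it is left $R^{(1)}$-linear, so $\langle a\Omega b,v\rangle=a\lambda(bv)$ is well defined.

The element $\tau_1\cdots\tau_{r-1}g_s$ equals $g_1$ if $r=s$. It lies in $V_{>s-1}\subset V_{>1}$ if $r<s$.

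If $r>s$, repeated use of Lemma 3.1 gives $\tau_{s+1}\cdots\tau_{r-1}g_s\in g_sR+V_{>s+1}$. Since $\tau_sg_s=\tau_s^2g_{s+1}$, multiplication by $\tau_s$ sends this into $V_{>s}$. The remaining crossings preserve $V_{>s}\subset\ker\lambda$. ∎

Extend the pairing to tensor powers by $\langle u'u,vv'\rangle=\langle u'\langle u,v\rangle,v'\rangle$. Then $\langle h_{\mathbf r},g_{\mathbf s}\rangle=\delta_{\mathbf{rs}}$. The element
$$\delta=\sum_rg_r\otimes h_r\in V\otimes U\cong\operatorname{End}(V_R)$$
is the identity, so it commutes with $R$. By definition, $W_f=\sum_rg_r\,d_f(h_r)$.

**Lemma 3.4.** *$\langle N',N\rangle=0$. Moreover, under (2.1),*
$$W_f=\sum_\nu\sum_{a=1}^n f_{\nu_a}(x_a)\,\gamma_a\,y_a\,e(\nu),\qquad\text{where }\gamma_a=\prod_{b\neq a}\zeta_{ab}. \tag{3.1}$$
*In particular, $W_f$ is central.*

*Proof.* Work over $F$. The elements $y_1=c^{-1}\pi\in V_F$ and $\xi_1=\Omega\in U_F$ commute with $\mathbb L\rtimes\mathfrak S^{(1)}$. Their $\mathfrak S_n$-conjugates $y_a$ and $\xi_a$ commute with $\mathbb L$. They form a right basis of $V_F$ and a left basis of $U_F$.

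We have $(V_{>1})_F=\bigoplus_{b>1}y_bR_F$. Expanding the crossings gives $g_1\in\gamma_1y_1+(V_{>1})_F$. Therefore
$$\langle\xi_a,y_b\rangle=\delta_{ab}\gamma_a^{-1},\qquad \delta=\sum_a\gamma_ay_a\otimes\xi_a.$$
This proves (3.1). The right side of (3.1) lies in $\mathbb L[y]^{\mathfrak S_n}$, so it is central.

By (2.1), $N$ lies in the right span of the elements $y_a\otimes y_b-y_b\otimes y_a$. These are orthogonal to all $\xi_a\otimes\xi_a$ and $\xi_a\otimes\xi_b+\xi_b\otimes\xi_a$. It thus suffices to check that the generators of $N'$ vanish in $(\mathbb L\otimes_k\bigwedge(\xi_1,\dots,\xi_n))\rtimes\mathfrak S_n$.

This is clear for $\Omega^2$. Write $\tau_1=\zeta s_1+\eta$, where $\zeta=\zeta_{12}$ and $\eta=-\epsilon_1/(x_1-x_2)$. Then $\xi_1\tau_1\xi_1=\xi_1\xi_2\zeta s_1$, and hence
$$\xi_1\tau_1\xi_1\tau_1+\tau_1\xi_1\tau_1\xi_1=\xi_1\xi_2\,\zeta\,(\eta+s_1(\eta))\,s_1=0. \qquad∎$$

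In type ADE, formula (3.1) for $W_\Lambda$ is, up to signs, the Whittaker term of the Gaiotto–Witten superpotential [BDF].

Define sub-bimodules $K_p\subset V^{\otimes p}$ by $K_0=R$, $K_1=V$ and
$$K_p=\ker(\partial:K_{p-1}\otimes A_1\to K_{p-2}\otimes A_2).$$
Here $\partial:K_p\otimes A\to K_{p-1}\otimes V\otimes A\to K_{p-1}\otimes A$ multiplies the last factor into $A$. Thus $K_2=N$ and $\partial^2=0$.

**Proposition 3.5.** *$K_p$ has a right basis $\kappa_{\mathbf r}$ indexed by the strictly increasing words of length $p$, where $\kappa_{\mathbf r}$ has leading word $\mathbf r$. The complex*
$$0\to K_n\otimes A\to\dots\to K_1\otimes A\to A\to R\to0$$
*is a free resolution of the right $A$-module $R$.*

*Proof.* We prove by induction on $m$ both the claim for $K_m$ and exactness in degree $m$. The cases $m\le1$ are clear. For $m\ge2$, consider
$$K_{m-1}\otimes A_1\to\dots\to K_1\otimes A_{m-1}\to A_m\to0. \tag{3.2}$$
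Its terms have right bases $[\mathbf r|\mathbf s]=\kappa_{\mathbf r}\otimes g_{\mathbf s}$, with $\mathbf r$ strictly increasing and $\mathbf s$ normal. Filter them by the concatenated word $\mathbf{rs}$.

Write $\mathbf r=\mathbf r't$, where $t$ is a letter. Then $\kappa_{\mathbf r}$ equals $\kappa_{\mathbf r'}\otimes g_t$ plus basis terms with larger words. By Proposition 3.2, modulo larger words,
$$\partial[\mathbf r't|\mathbf s]\equiv\begin{cases}[\mathbf r'|t\mathbf s]&\text{if }t\mathbf s\text{ is normal},\\0&\text{otherwise.}\end{cases}$$

A word of length $m$ can be cut into a strictly increasing word followed by a normal word exactly when its ascent set is $\{1,\dots,q\}$ for some $0\le q\le m-1$. The cut is then after $q$ or after $q+1$ letters, and the associated graded differential matches these two cuts.

In (3.2), the cut after $m$ letters is missing. So the associated graded complex has homology only at the left end, where it is free on the strictly increasing words. The filtration is finite. Hence (3.2) is exact elsewhere, and its leftmost kernel $K_m$ has the required basis. ∎

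**Proposition 3.6.** *$B_p$ is free of finite rank as a left $R$-module, and the pairing $B_p\times K_p\to R$ is perfect.*

*Proof.* The pairing is well defined by Lemma 3.4, since $K_p\subset V^{\otimes j}\otimes N\otimes V^{\otimes(p-j-2)}$ for each $j$. We show that the $h_{\mathbf r}$ with $\mathbf r$ strictly increasing span $B$ on the left. We may assume $n\geq2$.

We have $R=R^{(1)}+R^{(1)}\tau_1R^{(1)}$ and $\Omega^2=0$. So $B_2=R\,\Omega\tau_1\Omega\,R$. The relations of $B$ give $\Omega\tau_1\Omega R^{(2)}\subset R\,\Omega\tau_1\Omega$. By (K2), $B_2$ is spanned by
$$\Omega\tau_1\Omega\,(\tau_2\cdots\tau_{b-1})(\tau_1\cdots\tau_{a-1})=h_bh_a=h_{ab}\qquad(a<b).$$

For $a\geq b$, expand $h_{ab}$ in this spanning set. If the expansion is nonzero, let $a'b'$ be the largest word that occurs. Its coefficient is $\langle h_{ab},\rho_{a'b'}\rangle$, which forces $a'b'<ab$.

Moving coefficients to the left in $h_{\mathbf r}$ changes only later letters of $\mathbf r$. Hence, if $\mathbf r$ is not strictly increasing, $h_{\mathbf r}$ is a combination of $h_{\mathbf s}$ with $\mathbf s<\mathbf r$. This proves the spanning claim.

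Finally, the matrix $\langle h_{\mathbf r},\kappa_{\mathbf s}\rangle$ on strictly increasing words is unitriangular. Both assertions follow. ∎

**Proof of Theorem B(1).** Apply $\operatorname{Hom}_A(-,R)$ to the resolution in Proposition 3.5. The differentials become zero, so $\operatorname{Ext}^p_A(R,R)=B_p$ by Proposition 3.6. A class $b\in B_q$ lifts to the chain map that contracts the first $q$ tensor factors with $b$. Composition of contractions is multiplication in $B$. ∎

## 4. The centre

### 4.1. The length filtration

The length function on $\widetilde{\mathfrak S}_n$ is
$$\ell(w)=\sum_{1\le a<b\le n}\Big|\Big\lfloor\frac{w(b)-w(a)}n\Big\rfloor\Big|. \tag{4.1}$$
Let $\mathcal W=\mathbb N^n\rtimes\mathfrak S_n=\{w: w(1),\dots,w(n)\le n\}$.

Every $w\in\mathcal W$ has a reduced expression in $s_1,\dots,s_{n-1}$ and $\pi$. Indeed, if $w(r)>w(r+1)$ for some $1\le r<n$, pass to $ws_r$. Otherwise, either $w=1$, or $w(1)\leq0$ and $w\pi^{-1}\in\mathcal W$. Use such expressions to define $\tau_w\in A$.

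Put $\tau_0=\pi\tau_1\pi^{-1}$. By conjugation, (K1) holds for the relations of the affine Coxeter system. Matsumoto's theorem then shows that the algebra generated by $R$ and $\pi^{\pm1}$ is spanned over $\mathsf{Pol}$ by elements $\tau_w$, $w\in\widetilde{\mathfrak S}_n$. Expanding the crossings gives
$$\tau_w\in\zeta_w\,w+\sum_{\ell(w')<\ell(w)}\mathbb L\,w'. \tag{4.2}$$
Here $\zeta_w$ is the product of the $\zeta_{ab}$ over the inversions $a<b$ of $w^{-1}$, taken modulo simultaneous translation by $n$. In particular, the $\tau_w$ are independent. For translations,
$$\zeta_{y^\mu}=\prod_{a\neq b}\zeta_{ab}^{\max(\mu_a-\mu_b,0)},\qquad \ell(y^\mu)=\sum_{a<b}|\mu_a-\mu_b|. \tag{4.3}$$

Since $A\subset\bigoplus_{w\in\mathcal W}\mathbb Lw$, the triangularity in (4.2) gives
$$A=\bigoplus_{w\in\mathcal W}\mathsf{Pol}\,\tau_w.$$
In the associated graded ring for the length filtration, $\bar\tau_u\bar\tau_w=\bar\tau_{uw}$ if the lengths add, and $\bar\tau_u\bar\tau_w=0$ otherwise.

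### 4.2. Monopole operators

For $0\le p\le n$ and $\phi\in\mathsf{Pol}^{\mathfrak S^{(p)}}$, put
$$\mathsf m_p(\phi)=\sum_{u\in\mathfrak S_n/\mathfrak S^{(p)}}u\Big(\phi\prod_{a\le p<b}\zeta_{ab}\cdot y_1\cdots y_p\Big),\qquad z_p=\mathsf m_p(1).$$
These elements lie in $\mathbb L[y]^{\mathfrak S_n}$, which is the centre of $A_F$. Note that $z_n=\pi^n$.

**Lemma 4.1.** *$\mathsf m_p(\phi)\in A$.*

*Proof.* The element $v=c^{-p}$ is the longest of the minimal representatives of $\mathfrak S^{(p)}\backslash\mathfrak S_n$, and $\zeta_v=\prod_{a\le p<b}\zeta_{ab}$. Let $\sigma:R^{(p)}\to R^{(n-p)}$ be conjugation by $c^p$, and put $\theta=\zeta_vv$. For $a\in R_F^{(p)}$ we have
$$a\theta=\theta\sigma(a),\qquad \pi^pa=\sigma(a)\pi^p,\qquad \theta\pi^p=\zeta_v\,y_1\cdots y_p.$$

Define $t:R_F\to R_F^{(p)}$ by $t(a\theta)=a$, and $t(\mathbb Lw)=0$ for $w\notin\mathfrak S^{(p)}v$. For a minimal representative $u$, (4.2) gives $t(\tau_u)=\delta_{uv}$. Hence $t(R)\subset R^{(p)}$.

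As $u$ runs over the minimal representatives of $\mathfrak S^{(p)}\backslash\mathfrak S_n$, the element $u^{-1}v$ runs over those of $\mathfrak S_n/\mathfrak S^{(n-p)}$. Its length is $\ell(v)-\ell(u)$. Therefore
$$t(\tau_u\tau_{u'^{-1}v})=\delta_{uu'}\qquad\text{whenever }\ell(u)\le\ell(u').$$
This matrix is unitriangular. So $R$ has a left $R^{(p)}$-basis $(a_j)$ and a right $R^{(n-p)}$-basis $(b_j)$ with $t(a_jb_l)=\delta_{jl}$.

The element $\sum_jb_j\pi^p\phi\,a_j$ belongs to $A$. Since $\phi$ is central in $R_F^{(p)}$, this element does not depend on the choice of dual bases, even over $F$. The dual bases $a_u=u$ and $b_u=u^{-1}\theta$ show that it equals $\mathsf m_p(\phi)$. ∎

**Proposition 4.2.** *The $z_p$ with $1\le p\le n$ are algebraically independent over $S$, and $A$ is free of finite rank over $C=S[z_1,\dots,z_n]$.*

*Proof.* By (4.2) and (4.3), the symbol of $z_p$ is $\bar z_p=\sum_{|J|=p}\bar\tau_{y_J}$, where $y_J=\prod_{a\in J}y_a$.

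For $w\in\mathcal W$, let $\mathbf v(w)=(v_1<\dots<v_n)$ be the sorted list of $w(1),\dots,w(n)$. Left multiplication by $y_J$ subtracts $n$ from $p$ of these entries. Let $T_pw$ be the element obtained by choosing the $p$ smallest entries.

By (4.1), $\ell(T_pw)=\ell(w)+p(n-p)$, so the lengths add for this choice. Every other choice gives a lexicographically larger sorted list. Hence
$$\bar z_p\bar\tau_w=\bar\tau_{T_pw}+(\text{terms with larger }\mathbf v).$$
The operators $T_p$ commute and preserve the order on sorted lists. Thus $\bar z_1^{k_1}\cdots\bar z_n^{k_n}\bar\tau_w$ equals $\bar\tau_{T_1^{k_1}\cdots T_n^{k_n}w}$ plus terms with larger $\mathbf v$.

Put $v_{n+1}=n+1$. The operator $T_p$ adds $n$ to the gap $v_{p+1}-v_p$ and fixes the other gaps. Call $w$ *restricted* if all its gaps are at most $n$. There are finitely many restricted elements. Every element of $\mathcal W$ is uniquely of the form $T_1^{k_1}\cdots T_n^{k_n}w$ with $w$ restricted.

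Each degree in $\pi$ contains finitely many elements of $\mathcal W$. By unitriangularity, the elements $z_1^{k_1}\cdots z_n^{k_n}\tau_w$ with $w$ restricted form a $\mathsf{Pol}$-basis of $A$. Now apply (K3). ∎

In particular, $A$ is Noetherian.

**Proposition 4.3.** *The $\mathsf m_p(\phi)$ generate $Z$.*

*Proof.* Let $z=\sum_\mu a_\mu y^\mu$ be an element of $Z=A\cap\mathbb L[y]^{\mathfrak S_n}$. Choose $\mu$ with $a_\mu\ne0$ and $\ell(y^\mu)$ maximal. By symmetry we may assume that $\mu$ is weakly decreasing. By (4.2), $a_\mu=\phi\,\zeta_{y^\mu}$, where $\phi\in\mathsf{Pol}$ is invariant under the stabilizer $\mathfrak S_\mu$.

If $\mu=0$, subtract $\mathsf m_0(\phi)$. Otherwise write $\mu=\sum_j(1^{p_j}0^{n-p_j})$.

The subrings $\mathsf{Pol}^{\mathfrak S^{(p_j)}}$ generate $\mathsf{Pol}^{\mathfrak S_\mu}$. Indeed, the colour contents of the initial segments determine those of the blocks of $\mathfrak S_\mu$. Also, the polynomial $\prod(u-x_a)$, taken over one colour in one block, is a quotient of the corresponding monic polynomials for two initial segments. So $\phi$ is a sum of products $\prod_j\phi_j$ with $\phi_j\in\mathsf{Pol}^{\mathfrak S^{(p_j)}}$.

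The coefficient of $y^\mu$ in $\prod_j\mathsf m_{p_j}(\phi_j)$ is $\zeta_{y^\mu}\prod_j\phi_j$. By (4.3), a monomial $\prod_jy_{J_j}$ in this product is shorter than $y^\mu$ unless the sets $J_j$ are nested. In the nested case it is conjugate to $y^\mu$.

We can therefore remove the orbit of $y^\mu$ from $z$ while introducing only shorter terms. Induction finishes the proof. ∎

**Proof of Theorem A(2).** If the quiver has $h_{ij}$ arrows $i\to j$, take $P_{ij}(u,v)=(u-v)^{h_{ij}}$. Projection to one component $e(\nu)$ embeds $Z$ in $\mathbb C(x)[y]$. By Proposition 4.3, its image is generated by the functions
$$\sum_J\phi|_J\;\frac{\prod_{a\in J,\,b\notin J}(x_a-x_b)^{h_{\nu_a\nu_b}}}{\prod_{a\in J,\,b\notin J,\,\nu_a=\nu_b}(x_a-x_b)}\;y_J.$$
Here $J$ runs over the subsets with a given colour content, and $\phi$ is a partially symmetric polynomial.

Up to an overall sign, these are the positive fundamental monopole operators of [MW1, Def. 2.18]. They generate the coordinate ring of the BFN zastava space inside $\mathbb C(x)[y]$; see [Wee], [MW1] and [MW2, §1.1]. The identification with quasi-maps in type ADE is [BFN, Cor. 3.4]. ∎

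### 4.3. Proof of Theorem A(1)

Order $I$, and let $\nu_0\in I^\beta$ be the weakly increasing sequence. The algebra $e(\nu_0)Re(\nu_0)$ contains a tensor product of nil-Hecke algebras, which is a matrix algebra over $S$. Let $e$ be a diagonal matrix unit in it.

This idempotent has rank one in $R_F=\operatorname{End}_F(\mathbb L)$. Since $A_F=R_F\otimes_F\mathbb L[y]^{\mathfrak S_n}$, the ring $eAe$ is a commutative domain, and $z\mapsto ze$ embeds $Z$ in it.

**Claim.** *If $\mathfrak q\subset C$ is a prime of height at most one, then $A_{\mathfrak q}eA_{\mathfrak q}=A_{\mathfrak q}$.*

Let $\kappa$ be an algebraic closure of the residue field of $\mathfrak q$. Let $X\ne0$ be a finite-dimensional $A\otimes_C\kappa$-module. By Nakayama's lemma it suffices to show $eX\neq0$, or equivalently $e(\nu_0)X\ne0$.

Choose a weight $(\nu,\chi)$ of $\mathsf{Pol}$ on $X$, where $\chi\in\kappa^n$. Call a pair $\{a,b\}$ *bad* if $\nu_a\neq\nu_b$ and $Q_{\nu_a\nu_b}(\chi_a,\chi_b)=0$.

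The kernel of $\chi:k[x]\to\kappa$ lies over $\mathfrak q\cap S$, so it has height at most one. Every irreducible factor of $Q_{ij}$ involves both variables. Hence there is at most one bad pair.

If a bad pair exists, then $\mathfrak q\cap S\neq0$, so $\mathfrak q=(\mathfrak q\cap S)C$. Thus $\pi^n=z_n\notin\mathfrak q$, and $\pi$ is invertible on $X$. Applying a power of $\pi$, we may assume that the member of the bad pair with the smaller colour is in position $1$.

Now sort $\nu$ by exchanging adjacent entries that are out of order. The bad pair is never exchanged. By (K1), each exchange is realized by a crossing that is injective on the current generalized weight space. Hence $e(\nu_0)X\neq0$, proving the claim.

The source and target of $A\to\operatorname{End}_{eAe}(Ae)$ are reflexive $C$-modules, because the target is the kernel of a map between finite projective $C$-modules. By the claim and Morita theory, this map is an isomorphism in codimension one. It is therefore an isomorphism.

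Since $eAe$ is commutative, it acts on $Ae$ by central endomorphisms. Thus $eAe=Ze\cong Z$. This is a $C$-direct summand of $A$, so $Z$ is Cohen–Macaulay of dimension $2n$. Proposition 4.2 and Lemma 3.4 give the remaining assertions. ∎

## 5. Matrix factorizations

For a graded $A$-module $P$, put $\bar P=P/A_{\geq1}P$. Call $P$ *good* if it is bounded below and $\operatorname{Tor}^A_{>0}(R,P)=0$.

Since $A$ is a free right $R$-module, $A\otimes M$ is good for every bounded graded $R$-module $M$. By Proposition 3.5, the $n$-th syzygy of every finitely generated graded module is good.

**Lemma 5.1.** *Let $\varphi:P'\to P$ be a map of good modules with $\bar\varphi$ injective. Then $\varphi$ is injective and its cokernel is good.*

*Proof.* The right $A$-module $A_{\geq m}/A_{\geq m+1}$ is a direct sum of copies of $R$. Hence $\operatorname{Tor}_{>0}^A(A/A_{\geq m},P)=0$, and
$$A_{\geq m}P/A_{\geq m+1}P\cong A_m\otimes\bar P.$$
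The same holds for $P'$. So the associated graded map of $\varphi$ is injective. The filtrations are finite in each degree, so $\varphi$ is injective. The long exact Tor sequence gives the last assertion. ∎

**Proof of Theorem A(3).** In finite type, $R$ has finite graded global dimension over every field ([Mc]; see also [BKM]). The choice of the $Q_{ij}$ is immaterial, since in finite type any two choices agree after rescaling over an extension field. A $\mathbb Z$-graded ring of finite graded global dimension has finite global dimension [NvO].

Let $P$ be a finitely generated graded $A$-module. After $n$ syzygies it is good. From then on, reduction modulo $A_{\geq1}$ takes syzygies to syzygies. We eventually reach a good module $P'$ with $\bar P'$ projective over $R$. Lemma 5.1 and graded Nakayama give $P'\cong A\otimes\bar P'$, which is projective. The number of steps is bounded independently of $P$, so $A$ has finite global dimension.

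By the claim in §4.3, $Z$ is Morita equivalent to $A$ in codimension one. So $Z$ is regular in codimension one. Being Cohen–Macaulay, it is normal.

The $Z$-modules $A$ and $Ae$ are projective over $C$. They are therefore maximal Cohen–Macaulay, and in particular reflexive. In type ADE over $\mathbb C$, the zastava space is Gorenstein [BF]. Hence $A=\operatorname{End}_Z(Ae)$ is a noncommutative crepant resolution in the sense of [VdB]. ∎

### 5.1. The functors

For a left dg module $(M,d)$ over $(B,d_f)$, define
$$\Phi M=A\otimes M,\qquad D(a\otimes m)=a\otimes dm+\sum_rag_r\otimes h_rm.$$
This is well defined because $\delta$ commutes with $R$. The Leibniz rule gives
$$D^2(a\otimes m)=aW_f\otimes m+\sum_{r,s}ag_rg_s\otimes h_sh_rm .$$
By Proposition 3.6, $A_2\otimes B_2$ is the space of right $R$-linear maps $K_2\to A_2$. The element $\sum g_rg_s\otimes h_sh_r$ corresponds to the composite $K_2\subset V\otimes V\to A_2$, which is zero. So $\Phi M$ is a factorization of $W_f$.

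Since $\Phi M=\Phi B\otimes_BM$, the dg functor $\Phi$ has the right adjoint
$$\Psi P=\operatorname{Hom}_A(\Phi B,P).$$
As a graded $R$-module,
$$\Psi P=\operatorname{Hom}_R(B,P)=\bigoplus_{p=0}^nK_p\otimes P,$$
with $K_p$ in cohomological degree $p$. Up to signs, its differential has three components:

- the map $D$ of $P$;
- the transpose of $d_f$;
- the map $\psi\mapsto\big(b\mapsto\sum_rg_r\psi(h_rb)\big)$.

The last component is the Koszul differential $\partial$, because $\sum_rg_r\langle h_r,v\rangle=v$ for $v\in V$.

**Lemma 5.2.** *Let $P$ be a finitely generated factorization. Then $\Psi P\in D^{\rm fg}(B,d_f)$. If $P$ is good, evaluation at $1$ gives a quasi-isomorphism $\Psi P\to\bar P$.*

*Proof.* Give $K_p\otimes P^j$ the weight $2p+j$. The three components of the differential raise weight by $1$, $2$ and $0$, respectively. The weight filtration is finite in each cohomological degree.

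The cohomology of the associated graded complex is $\operatorname{Tor}^A_*(R,P)$. This is finitely generated over $R$, because $A$ is Noetherian and the Tor groups vanish above $n$. If $P$ is good, evaluation at $1$ is a quasi-isomorphism on associated graded complexes. ∎

The functor $\Psi$ is exact on underlying modules. It therefore induces a triangulated functor
$$\Psi:\mathrm{MF}(A,W_f)\to D^{\rm fg}(B,d_f).$$
For a finitely generated dg module $M$, the composite $M\to\Psi\Phi M\to\overline{\Phi M}=M$ is the identity. By Lemma 5.2,
$$\text{the unit }M\to\Psi\Phi M\text{ is a quasi-isomorphism.} \tag{5.1}$$

For a graded $A$-module $L$, let $G(L)=L\oplus DL$ be the factorization freely generated by $L$. It is contractible, with homotopy $l+Dl'\mapsto l'$.

Every finitely generated factorization $P$ is a quotient of some $G(L)$ with $L$ finite and free. If $P'$ is the kernel, then $P\cong P'[1]$ in $\mathrm{MF}$. So, up to shift, we may replace $P$ by an arbitrarily high syzygy.

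**Lemma 5.3.** *If $\Psi P$ is acyclic, then $P=0$ in $\mathrm{MF}(A,W_f)$.*

*Proof.* We may assume $P$ is good. Then $\bar P$ is a bounded acyclic complex. We use induction on its length. If $\bar P=0$, then $P=0$.

Otherwise, let $j$ be the lowest degree of $P$, so that $P^j=\bar P^j$. The natural map $\varphi:G(A\otimes P^j)\to P$ reduces to a map of complexes
$$\bar\varphi:(P^j\xrightarrow{\ \mathrm{id}\ }P^j)\longrightarrow\bar P.$$
This is injective because $\bar P$ is acyclic. By Lemma 5.1, $\varphi$ is injective with good cokernel $P''$. The complex $\bar P''$ is acyclic and shorter than $\bar P$. Since the source of $\varphi$ is contractible, $P\cong P''$ in $\mathrm{MF}$. ∎

### 5.2. Proof of Theorem B(2)

The dg algebra $B$ lies in nonpositive degrees and is finite over the Noetherian ring $R$. So every object of $D^{\rm fg}$ has a bounded above semifree resolution $X$ whose components are finitely generated over $R$. For large $l$, the quotient
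$$M=X/(X^{<-l}+dX^{-l-1})$$
is a finitely generated dg module quasi-isomorphic to $X$. By (5.1), $\Psi$ is essentially surjective.

To prove fullness, take a morphism $\Psi P\to\Psi P'$ in the derived category. Represent it by maps $\Psi P\leftarrow X\to\Psi P'$, where $X$ is such a resolution. Both targets are bounded below, so both maps factor through $M$ for large $l$. Adjunction gives
$$P\xleftarrow{\ q\ }\Phi M\xrightarrow{\ g\ }P'.$$
By (5.1), $\Psi q$ is a quasi-isomorphism. By Lemma 5.3, $q$ is invertible in $\mathrm{MF}$. The morphism $gq^{-1}$ lifts the given one.

To prove faithfulness, suppose $\Psi a=0$, and complete $a$ to a triangle $P\xrightarrow aP'\xrightarrow bP''$. Then $\Psi b$ is a split monomorphism. By fullness there is $b'$ with $\Psi(b'b)=\mathrm{id}$. Lemma 5.3 shows that $b'b$ is invertible. Since $ba=0$, we get $a=0$.

Thus $\Psi$ is an equivalence, and by (5.1) its inverse is given by $\Phi$. The statement about $R^\Lambda$ follows from the quasi-isomorphism $(B,d_\Lambda)\to R^\Lambda$. ∎

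**Remarks.**

1. For $f=0$, the category $\mathrm{MF}(A,0)$ is the ordinary derived category of finitely generated dg $A$-modules. Indeed, if $P$ is acyclic, filtering by $p$ shows that $\Psi P$ is acyclic, and Lemma 5.3 applies.
2. The construction respects the additional gradings of [NV] when $f$ is homogeneous. One gives $V$ the grading dual to that of $U$.
3. For Verma modules, restriction produces infinite direct sums. The proof above applies unchanged to dg modules with bounded cohomology, and to bounded below factorizations whose groups $\operatorname{Tor}_*^A(R,P)$ lie in finitely many degrees. Restriction preserves this larger class of dg modules.

## 6. The categorical action

The Naisse–Vaz action is generated by the restriction functors $\mathsf E_iM=e(*,i)M$, from $B(\beta+\alpha_i)$-modules to $B(\beta)$-modules, and by their left adjoints. Here $e(*,i)$ is the sum of the $e(\nu)$ with $\nu_{n+1}=i$.

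Put $A'=A(\beta+\alpha_i)$, with generators $\pi'$ and $g'_r$. For a factorization $P$ over $A'$, define
$$\mathbf E_iP=e(*,i)(P/\pi'P).$$
This is killed by $z_{n+1}=\pi'^{\,n+1}$, whose zero locus is the boundary of the zastava. The next proposition is the precise form of Theorem B(3).

**Proposition 6.1.** *Let $R(\beta)$ act on the first $n$ strands, and let $\pi$ act by $\tau_n\pi'$. Then $\mathbf E_iP$ is a factorization of $W_f$ over $A(\beta)$. Moreover, $\mathbf E_i\Phi M\cong\Phi\mathsf E_iM$ naturally for all dg modules $M$.*

*Proof.* Put $J=\pi'A'$ and $\tilde\pi=\tau_n\pi'$. Left multiplication by $\mathsf{Pol}$ and by $\tau_1,\dots,\tau_{n-1}$ preserves $J$. So does left multiplication by $\tilde\pi$, because $\tau_n\pi'^2=\pi'^2\tau_1$. All these elements commute with $e(*,i)$.

By (K1), $\tilde\pi$ satisfies the first two relations of $A(\beta)$ modulo $J$. For the third relation, when $n\geq2$, we have
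$$\tilde\pi^2\tau_1-\tau_{n-1}\tilde\pi^2=(\tau_n\tau_{n-1}\tau_n-\tau_{n-1}\tau_n\tau_{n-1})\pi'^2\in J.$$
So the action is well defined. The element $g_r$ acts by $g_r'$ for $r\le n$, while $g'_{n+1}\in J$. Hence the two potentials act in the same way.

By Proposition 3.2, $J$ is spanned by the normal monomials beginning with the letter $n+1$. So $A'/J$ has a right basis of normal monomials in the letters $1,\dots,n$. It follows that
$$A(\beta)\otimes_{R(\beta)}e(*,i)M\longrightarrow\mathbf E_i\Phi M$$
is an isomorphism. It commutes with the differentials, because the term $g'_{n+1}\otimes h_{n+1}m$ vanishes in the quotient. ∎

## 7. Proof of Theorem C

Take $d_f=d_\Lambda$, and put $E=\operatorname{End}_A(\Phi B)^{\rm op}$. The right action of $B$ on $\Phi B$ gives a dg algebra map $B\to E$. This map is the unit in (5.1), so we have quasi-isomorphisms
$$R^\Lambda\longleftarrow(B,d_\Lambda)\longrightarrow E.$$
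They identify the derived categories and the Hochschild cohomology rings, compatibly with the action of the latter on the former.

Each element of $Z$ gives a central cocycle of even degree in $E$. Multiplication by it is a bimodule map. This defines
$$Z\to HH^*(E)\cong HH^*(R^\Lambda).$$
The resulting action of $z\in Z$ on the $E$-module $\Psi P$ is $\Psi(z\cdot\mathrm{id}_P)$. So the equivalence of Theorem B is $Z$-linear.

Now suppose $\beta$ has finite type, and let $M,M'$ correspond to factorizations $P,P'$. By Theorem A(3) and the syzygy construction in §5.1, we may assume that $P$ is a finitely generated projective $A$-module. Then $\operatorname{Hom}_A(P,-)$ sends totalizations of short exact sequences to acyclic complexes. Therefore
$$\operatorname{Ext}^*_{R^\Lambda}(M,M')\cong H^*\operatorname{Hom}_A(P,P').$$

The complex on the right is finitely generated over $C=S[z_1,\dots,z_n]$, and its differential is $C$-linear. So its cohomology is finitely generated over $C$. Each Ext group is finite-dimensional and $S$ lies in degree zero. Hence the cohomology is finitely generated over $k[z_1,\dots,z_n]$.

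For the statement about Hochschild cohomology, we may extend scalars and assume $k$ is algebraically closed. Every simple $R^\Lambda$-bimodule then has the form $\operatorname{Hom}_k(L,L')$ with $L,L'$ simple, and
$$HH^*(R^\Lambda,\operatorname{Hom}_k(L,L'))=\operatorname{Ext}^*_{R^\Lambda}(L,L').$$
Induction along a bimodule composition series of $R^\Lambda$ shows that $HH^*(R^\Lambda)$ is finitely generated over $k[z_1,\dots,z_n]$. ∎
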